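\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\et}{\text{\rm\'et}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\title{\bf Unramified cohomology of \\ rationally connected varieties of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

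\begin{document}
\maketitle

\begin{abstract}
For integers $m,n\geq 2$ with $n\geq 2+\log_2\log_2 m$, we construct a smooth projective rationally connected complex variety of dimension $n+1$ with an unramified cohomology class of degree $n$ and order $m$. The examples of Asok have dimension exponential in $n$, and those of Schreieder have dimension at least $n+m-1$. In particular, the primes that occur in the unramified cohomology of rationally connected varieties grow at least doubly exponentially with the dimension. For $n\geq 3$ our varieties have trivial Brauer group, and for $m\leq 3$ they are unirational. For every prime $\ell$ and every $n\geq 2$ we also give a unirational variety of dimension $\max(\ell,n)+1$ with a non-trivial $\ell$-torsion class of degree $n$.
\end{abstract}

\section{Introduction}
Let $K$ be a finitely generated extension of $\C$. Each discrete valuation $\nu$ of $K/\C$, with residue field $\kappa_\nu$, gives a residue map $\partial_\nu\colon H^n(K,\Z/m)\to H^{n-1}(\kappa_\nu,\Z/m)$ in Galois cohomology. The classes killed by all of these maps form the unramified cohomology group $H^n_{ur}(K/\C,\Z/m)$ of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. For a smooth projective model $X$ of $K$ we denote it by $H^n_{ur}(X,\Z/m)$. If $n>0$, this group is zero when $X$ is stably rational. It is also zero when $n>\dim X$.

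Non-zero classes on rationally connected varieties were first found in degree $2$, by Artin and Mumford \cite{AM}. Colliot-Th\'el\`ene and Ojanguren reached degree $3$, and Peyre \cite{Peyre} degree $4$. Asok \cite[Theorems 1 and 3]{Asok} then treated every degree $n\geq 2$ and every prime $\ell$, using norm varieties. For $\ell=2$ his varieties are unirational and have no unramified cohomology in degrees $0<i<n$. Their dimension grows exponentially with $n$, and he asked which degrees and primes can occur in a given dimension \cite[Question 4.5]{Asok}.

The best previous answer known to us is due to Schreieder. He obtained unirational examples of dimension $n+1$ for $m=2$ \cite[Theorem 1.5]{Sch19}. For general $m$ he produced a class of degree $n$ and order $m$ on a rationally connected variety of dimension $N$ whenever
\begin{equation}\label{eq:sch}
\log_2(m+1)\leq n\leq N+1-m,
\end{equation}
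and he raised the question of whether the upper bound is sharp \cite[Theorem 1.4]{Sch21}. In the range \eqref{eq:sch}, the order of the class is smaller than the dimension. We show that it can be very much larger. Put $d_0=1$ and $d_j=d_{j-1}(d_{j-1}+1)$, so that
\[
d_1=2,\quad d_2=6,\quad d_3=42,\quad d_4=1806,\quad d_5=3263442,\quad\ldots,\qquad d_j\geq 2^{2^{j-1}}\quad(j\geq1).
\]

\begin{thmintro}[See Theorem \ref{thm:main}]\label{intro:main}
Let $m,n\geq 2$ be integers with $m\leq d_{n-1}$; this holds if $n\geq 2+\log_2\log_2 m$. There is a smooth projective rationally connected complex variety $X$ of dimension $n+1$ such that $H^n_{ur}(X,\Z/m)$ contains an element of order $m$. For $n\geq 3$ it has the following further properties.
\begin{itemize}
\item[i)] The map $H^i_{\et}(X,\Z/N)\to H^i_{ur}(X,\Z/N)$ is zero for all $0<i<n$ and all $N$. In particular, $H^1_{ur}(X,\Z/N)=H^2_{ur}(X,\Z/N)=0$.
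\item[ii)] If $m\leq 3$, then $X$ is unirational.
\end{itemize}
\end{thmintro}

For example, the prime $1801$ occurs on a rationally connected sixfold, whereas \eqref{eq:sch} requires dimension $1811$. The dimension $n+1$ exceeds the trivial lower bound by one. It is the least possible for $n=2$, and also for $n=3$ by \cite[Th\'eor\`eme 1.2]{CTV}. The same construction covers all the pairs $(\ell,n)$ considered by Asok.

\begin{thmintro}[See Theorem \ref{thm:main}]\label{intro:primes}
For every prime $\ell$ and every $n\geq 2$, there is a smooth projective rationally connected complex variety $X$ of dimension $n+\lceil \ell/d_{n-1}\rceil$ with $H^n_{ur}(X,\Z/\ell)\neq 0$.
\end{thmintro}

A different choice of the parameters gives unirational varieties.

\begin{thmintro}[See Theorem \ref{thm:uni}]\label{intro:uni}
Let $m,n\geq 2$, and suppose that $m$ is prime or that $m\leq n$. There is a smooth projective unirational complex variety $X$ of dimension $\max(m,n)+1$ such that $H^n_{ur}(X,\Z/m)$ contains an element of order $m$.
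\end{thmintro}

\begin{remintro}
Theorem \ref{intro:main} retains only part of Asok's vanishing statement. For $n=3$ it gives the vanishing of all unramified cohomology in degrees $0<i<n$. For $n\geq 4$ we do not exclude unramified classes of degree $3\leq i<n$ that fail to come from $H^i_{\et}(X,\Z/N)$.
\end{remintro}

In the examples of Asok and Schreieder, the class is pulled back from the base of a fibration whose rationally connected fibers kill its ramification. A rationally connected variety of dimension less than $\ell-1$ has index prime to $\ell$ \cite{ELW}, so that method needs fibers of dimension at least $\ell-1$. Our class is the symbol of $n$ independent variables. In Theorem \ref{intro:main}, the generic fiber over the space of these variables is a curve, in general of large genus. Rational connectivity comes from a second fibration, over a rational surface, whose fibers are weighted Fano hypersurfaces.

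Two ideas come from earlier work. The first, which originates in \cite{CTO} and is developed in \cite{Sch19,Sch21}, is to make a symbol vanish over the completion at every valuation where it could ramify. The second, due to Schreieder \cite{Sch19,Sch21}, is to prove non-vanishing by degenerating to a variety with a rational point. The numbers $d_j+1$ form Sylvester's sequence, a familiar source of extremal weighted hypersurfaces; see for instance \cite{ETW}.

Section \ref{sec:constr} constructs the varieties and studies their geometry. Section \ref{sec:van} treats the lower degrees. In Section \ref{sec:nonvan} we exhibit the unramified class, prove the theorems, and list some questions that remain.

\section{Unramified cohomology and norm forms}\label{sec:constr}
All fields contain $\overline{\Q}$. We identify $\mu_m$ with $\Z/m$, and write $(x_1,\ldots,x_n)\in H^n(E,\Z/m)$ for the cup product of the Kummer classes of $x_1,\ldots,x_n\in E^*$. A variety is called rationally connected if its smooth projective models are.

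\subsubsection*{Residues and specialization}
We use \cite{CT} as a general reference, and record three standard facts.

\begin{lem}\label{lem:standard}
Let $E$ be a field.
\begin{itemize}
\item[i)] The symbol $(x_1,\ldots,x_n)$ has order $m$ over the rational function field $E(x_1,\ldots,x_n)$.
\item[ii)] The map $H^n(E,\Z/m)\to H^n(E',\Z/m)$ is injective if $E'=E((\varepsilon))$, or if $E'$ is the function field of an integral $E$-variety with a smooth rational point.
\item[iii)] If $E\subset E'$ are algebraically closed and $V$ is an integral $E$-variety, then $H^n(E(V),\Z/m)\to H^n(E'(V),\Z/m)$ is injective.
\end{itemize}
\end{lem}

\begin{proof}
For (i), take $n$ successive residues. In (ii), a class $\beta$ is the residue of $(\varepsilon)\cup\beta$, and a smooth rational point embeds the function field in an iterated Laurent series field over $E$. In (iii), a class in the kernel vanishes on a dense open subset of $V\times T$ for some $E$-variety $T$. Restrict to $V\times\{t\}$ for a general $t\in T(E)$.
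\end{proof}

\subsubsection*{Constructing the varieties}
Fix integers $m,n\geq 2$ and $k\geq 1$, and put $r=n-1$. We always assume that
\begin{equation}\label{eq:k}
k\text{ is smaller than every prime factor of } m.
\end{equation}
This is automatic for $k=1$. Fix also positive integers $w_0,\ldots,w_r$, called the weights, and a transcendental number $\lambda\in\C$. Put $W_j=w_0+\cdots+w_j$. In independent variables $c,t_1,\ldots,t_r,s,y_1,\ldots,y_k$, define
\[
h_j=\frac{t_j^{w_j}}{(1+t_j)^{W_j}},\qquad f=h_1\cdots h_r,\qquad u=\frac{(1+c)^2(1-cs^m)}{\lambda cs},
\]
and consider the norm form
\[
P(y)=\prod_{\theta^m=c}\bigl(1-\theta y_1-\theta^2y_2-\cdots-\theta^ky_k\bigr)\in\Z[c,y_1,\ldots,y_k].
\]
For $k=1$ this is $1-cy_1^m$. Let $F=\C(c,t_1,\ldots,t_r)$, and let $V\subset\A^{k+1}_F$ be the hypersurface with coordinates $s,y$ given by
\begin{equation}\label{eq:V}
(1+c)^2(1-cs^m)\,P(y)=\lambda csf.
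\end{equation}

\begin{lem}\label{lem:integral}
The hypersurface $V$ is geometrically integral. In $F(V)$ the element $s$ is transcendental over $F$, and $y_1,\ldots,y_k$ are algebraically independent over $F$.
\end{lem}

\begin{proof}
View \eqref{eq:V} as a polynomial in $y$ over $\overline F[s]$. It has degree $m$. It is primitive, since its constant term is prime to the coefficient of $y_1^m$. Setting $y_2=\cdots=y_k=0$ preserves the degree and gives a multiple of $cy_1^m-(1-f/u)$. This is irreducible over $\overline F(s)$, because $1-f/u$ has a simple pole at each root of $1-cs^m$. So the original polynomial is irreducible. The last assertions hold because it involves both $y$ and $s$.
\end{proof}

\begin{defn}\label{defn:X}
Let $K=F(V)$, and let $X=X(m,k,w)$ be a smooth projective model of $K/\C$. Thus $\dim X=n+k$, and in $K$ we have
\begin{equation}\label{eq:main}
uP(y)=f.
\end{equation}
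\end{defn}

It is convenient to have other coordinates in place of the $t_j$. Let $1\leq q\leq r$, let $z_0,\ldots,z_q$ be variables subject to $\sum z_j=1$, and put $\sigma_j=z_0+\cdots+z_j$. The substitution $t_j=z_j/\sigma_{j-1}$ for $1\leq j\leq q$ is birational, since $1+t_j=\sigma_j/\sigma_{j-1}$ and $\sigma_q=1$. It gives $h_j=z_j^{w_j}\sigma_{j-1}^{W_{j-1}}/\sigma_j^{W_j}$, and so
\begin{equation}\label{eq:z}
h_1\cdots h_q=z_0^{w_0}z_1^{w_1}\cdots z_q^{w_q}.
\end{equation}

\subsubsection*{Sylvester weights and rational connectivity}
Put $a_j=d_{j-1}+1$ and $d=d_r$. The integers $a_1=2$, $a_2=3$, $a_3=7,\ldots$ are pairwise coprime, and induction gives
\[
a_1\cdots a_r=d,\qquad \frac1{a_1}+\cdots+\frac1{a_r}=1-\frac1d.
\]
The \emph{Sylvester weights} are $w_0=1$ and $w_j=d/a_j$ for $1\leq j\leq r$. They satisfy $w_1+\cdots+w_r=d-1$.

With these weights, take $q=r$ above and substitute $z_j=\xi_j^{a_j}/(\xi_1\cdots\xi_r)$ for $1\leq j\leq r$. The exponent matrix has determinant $d\,(1-\sum 1/a_j)=1$, so this substitution is birational too. We have $z_1^{w_1}\cdots z_r^{w_r}=\xi_1\cdots\xi_r$, and \eqref{eq:z} becomes
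\[
f=\xi_1\cdots\xi_r-\xi_1^{a_1}-\cdots-\xi_r^{a_r}.
\]
Hence $X$ is birational to the total space of the family of affine hypersurfaces
\begin{equation}\label{eq:Y}
uP(y)+\xi_1^{a_1}+\cdots+\xi_r^{a_r}=\xi_1\cdots\xi_r
\end{equation}
over an open subset of the $(c,s)$-plane. Rescaling the $y_j$ shows that a fiber depends, up to isomorphism, only on the value of $u$. We write $Y_u\subset\A^{r+k}_\C$ for the hypersurface \eqref{eq:Y} with $c=1$ in $P$ and with $u\in\C^*$ regarded as a constant.

To control its singularities we use Elkik's theorem \cite{Elkik}: if a Cartier divisor has rational singularities, then so does the ambient variety along that divisor.

\begin{lem}\label{lem:rational}
Let $g\in\C[\xi_1,\ldots,\xi_r]$ be non-zero and let $e\geq 1$. The hypersurface $x_1\cdots x_e=g(\xi)$ has rational singularities.
\end{lem}

\begin{proof}
The hypersurface is flat over $\xi$-space and smooth where $g\neq 0$. Through a zero of $g$, choose a line on which $g$ is not identically zero. The preimage of this line is cut out by a regular sequence. In a suitable analytic coordinate $\tau$ on the line it has the equation $x_1\cdots x_e=\tau^b$. This is a normal toric variety, so it has rational singularities. Now apply Elkik's theorem $r-1$ times.
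\end{proof}

\begin{prop}\label{prop:fano}
If $m\leq kd$, then $Y_u$ is integral and rationally connected for all but finitely many $u\in\C^*$.
\end{prop}

\begin{proof}
Introduce a variable $\eta$ and set $\deg\eta=1$, $\deg y_j=d$ and $\deg\xi_j=mw_j$. The polynomial
\begin{equation}\label{eq:G}
G=u\prod_{\zeta^m=1}\Bigl(\eta^d-\sum_{j=1}^k\zeta^jy_j\Bigr)+\sum_{j=1}^r\xi_j^{a_j}-\eta^m\xi_1\cdots\xi_r
\end{equation}
is homogeneous of degree $md$. Let $C\subset\A^{r+k+1}$ be its zero scheme and $C^*=C\setminus\{0\}$. We first show that $C^*$ has rational singularities. By the Vandermonde determinant, any $k$ of the $m$ linear forms $\sum_j\zeta^jy_j$ are independent, and no $k+1$ of the affine forms $1-\sum_j\zeta^jy_j$ have a common zero.

The open set $\eta\neq0$ of $C^*$ is $\Gm\times Y_u$. Near a point of $Y_u$ with $P(y)=0$, we can choose analytic coordinates on $y$-space in which $uP=x_1\cdots x_e$. Lemma \ref{lem:rational} then applies with $g=f$. At a singular point with $P(y)\neq0$, the number $u$ would be the quotient of a critical value of $f$ by a non-zero critical value of $P$. We exclude these finitely many $u$.

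Next consider the Cartier divisor $\eta=0$ in $C^*$. Its equation is
\[
\pm u\prod_{\zeta^m=1}\Bigl(\sum_j\zeta^jy_j\Bigr)+\sum_j\xi_j^{a_j}=0.
\]
It is smooth where $\xi\neq0$. Where $\xi=0$ we have $y\neq 0$, so the linear forms that vanish at the point are independent, and Lemma \ref{lem:rational} applies again. By Elkik's theorem, $C^*$ has rational singularities along $\eta=0$.

Thus $C^*$ is normal, and it has canonical singularities because it is Gorenstein \cite[Corollary 5.24]{KM}. The hypersurface $C$ has dimension at least $2$, so it is normal by Serre's criterion. It is connected, and therefore integral. The quotient $\overline Y=C^*/\Gm$ is a normal projective variety containing $Y_u$ as a dense open subset.

The action of $\Gm$ is free where $\eta\neq0$. For a prime divisor $D$ of $\overline Y$, let $b_D$ be the order of the stabilizer of a general point above $D$, and put $\Delta=\sum_D(1-1/b_D)D$. For each coordinate $x$, the slice $C_x=C\cap\{x=1\}$ has canonical singularities, because $\Gm\times C_x\to C^*$ is \'etale. The open sets $C_x/\mu_{\deg x}$ cover $\overline Y$, and $K_{\overline Y}+\Delta$ pulls back to $K_{C_x}$. So $(\overline Y,\Delta)$ is klt by \cite[Proposition 5.20]{KM}. The degrees of the variables add up to $1+kd+m(d-1)$, and adjunction gives
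\[
K_{\overline Y}+\Delta\sim_{\Q}\mathcal O_{\overline Y}\bigl(md-1-kd-m(d-1)\bigr)=\mathcal O_{\overline Y}(m-kd-1).
\]
This is anti-ample since $m\leq kd$. A projective klt pair with anti-ample log canonical class is rationally connected, by Zhang's theorem \cite[Theorem 1]{Zhang}.
\end{proof}

\begin{cor}\label{cor:rc}
For the Sylvester weights and $m\leq kd_{n-1}$, the variety $X(m,k,w)$ is rationally connected.
\end{cor}

\begin{proof}
The function $u$ on the $(c,s)$-plane is not constant, so the general fiber of \eqref{eq:Y} is rationally connected. The base is rational, and we conclude by \cite[Corollary 1.3]{GHS}.
\end{proof}

\subsubsection*{Unirationality}

\begin{prop}\label{prop:cubic}
For the Sylvester weights, $n\geq3$ and $m\leq3$, the variety $X(m,1,w)$ is unirational.
\end{prop}

\begin{proof}
Over $E=\C(c,s,\xi_3,\ldots,\xi_r)$, the equation \eqref{eq:Y} defines an affine cubic surface. Its projective closure is
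\[
x_0\xi_1^2+\xi_2^3-Ax_0\xi_1\xi_2+Bx_0^3-ucy^mx_0^{3-m}=0
\]
with $A,B\in E$. The surface is geometrically irreducible, because the discriminant of the affine equation with respect to $\xi_1$ has degree $3$ in $\xi_2$. The four partial derivatives are linearly independent, so it is not a cone. It contains the smooth rational point $x_0=\xi_2=y=0$. Such a cubic is unirational over $E$ by \cite[Theorem 1.2]{Kollar}, and $E$ is purely transcendental over $\C$.
\end{proof}

The next argument extends the classical parametrization of a cubic surface written in the form $l_1l_2l_3=l_4l_5l_6$.

\begin{prop}\label{prop:uni}
Let $q=\min(r,m-1)$ and $k=m-q$, and suppose that \eqref{eq:k} holds. Take $w_0=k$ and $w_1=\cdots=w_r=1$. If $\theta^m=c$, then $K(\theta)$ is purely transcendental over $\C$.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive $m$-th root of unity, and put $p_i=1-\sum_j\zeta^{ij}\theta^jy_j$ for $1\leq i\leq m$. By \eqref{eq:z}, the equation \eqref{eq:main} reads
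\[
p_1\cdots p_m=u'z_0^kz_1\cdots z_q,\qquad u'=u^{-1}h_{q+1}\cdots h_r\in\C(\theta,s,t_{q+1},\ldots,t_r).
\]
Set $\pi(i)=i$ for $i\leq q$, and $\pi(i)=0$ for the remaining $k$ indices. The elements $g_i=p_i/z_{\pi(i)}$ then satisfy $g_1\cdots g_m=u'$. The values $Y_j=\theta^jy_j$ and $Z_j=z_j$ solve the system
\[
1-\sum_{j=1}^k\zeta^{ij}Y_j=g_iZ_{\pi(i)}\quad(1\leq i\leq m),\qquad\sum_{j=0}^qZ_j=1,
\]
which consists of $m+1$ linear equations in $m+1$ unknowns over $\C(g_1,\ldots,g_m)$.

We claim that this system is non-singular. After the substitution $Z_j=z_jR_j$, the associated homogeneous system is
\[
-\sum_j\zeta^{ij}Y_j=p_iR_{\pi(i)},\qquad\sum_jz_jR_j=0.
\]
Its determinant is a polynomial in the elements $\theta y_1,\ldots,\theta^ky_k,z_1,\ldots,z_q$, which are algebraically independent by Lemma \ref{lem:integral}. Specialize all of them to $0$, so that $z_0=1$ and $p_i=1$. The last equation gives $R_0=0$. The $k$ equations with $i>q$ then give $Y=0$ by Vandermonde, and the others give $R_1=\cdots=R_q=0$. This proves the claim.

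It follows that $K(\theta)$ is generated over $\C$ by $\theta,s,t_{q+1},\ldots,t_r,g_1,\ldots,g_{m-1}$. The number of these generators is $2+(r-q)+(m-1)=n+k$, which is the transcendence degree.
\end{proof}

\section{Vanishing results}\label{sec:van}
In this section $k=1$, $n\geq3$, and $w$ denotes the Sylvester weights.

\begin{thm}\label{thm:van}
Let $X=X(m,1,w)$. For all $N\geq 2$ and $0<i<n$, the map $H^i_{\et}(X,\Z/N)\to H^i(K,\Z/N)$ is zero. In particular, $H^i_{ur}(X,\Z/N)=0$ for $i=1,2$.
\end{thm}

Let $L=\C(c,s)$, and let $Y$ be the affine $L$-variety \eqref{eq:Y}. The main step is to compute its cohomology in low degrees.

\begin{lem}\label{lem:monodromy}
The variety $Y$ is smooth, and $H^i(L,\Z/N)\to H^i_{\et}(Y,\Z/N)$ is surjective for $i\leq r$.
\end{lem}

\begin{proof}
Put $u=\rho^{-d}$ and $x_j=\rho^{w_j}\xi_j$. This identifies $Y_u$ with
\[
B_\rho\colon\quad 1-y^m+x_1^{a_1}+\cdots+x_r^{a_r}=\rho\,x_1\cdots x_r.
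\]
Homogenize this equation as in \eqref{eq:G}. At $\rho=0$, the resulting polynomial and its restriction to $\eta=0$ both have an isolated singularity at the origin. The same is therefore true for $\rho$ in a small disc. Intersect with the unit sphere, and apply Ehresmann's theorem equivariantly for the weighted circle action. After removing $\eta=0$ and dividing by the circle, we find that the $B_\rho$ are smooth and form a topologically trivial family over the disc. In particular, $Y$ is smooth.

The variety $B_0$ is the Milnor fiber of a Brieskorn--Pham polynomial. By Pham's computation \cite[\S9]{Milnor}, it has the homotopy type of a bouquet of $r$-spheres. Moreover, the automorphism $T$ that multiplies each $x_j$ by $e^{2\pi i/a_j}$ and fixes $y$ acts on $H^r(B_0,\Z)$ with eigenvalues of the form $\omega=\omega_1\cdots\omega_r$, where $\omega_j^{a_j}=1$ and $\omega_j\neq1$. Since $r\geq2$ and the $a_j$ are pairwise coprime, the order of $\omega$ is not a prime power. So $1-\omega$ is an algebraic unit. Hence $\det(1-T)=\pm1$, and $T$ fixes no non-zero element of $H^r(B_0,\Z/N)$.

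The family \eqref{eq:Y} is a topological fibration over a dense Zariski open subset of the $(c,s)$-plane. For general fixed $c$, this subset contains a small punctured disc around $s=0$, and $u^{-1}$ is a local coordinate at $s=0$. Going once around the puncture multiplies $\rho$ by $e^{2\pi i/d}$, so the monodromy is $T^{\pm1}$. We conclude that $Y_{\overline L}$ is connected, that $H^i_{\et}(Y_{\overline L},\Z/N)=0$ for $0<i<r$, and that $H^r_{\et}(Y_{\overline L},\Z/N)$ has no non-zero Galois invariants. The Hochschild--Serre spectral sequence now gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
The image of $H^i_{\et}(X,\Z/N)$ in $H^i(K,\Z/N)$ does not depend on the smooth projective model, as one sees by pulling back and pushing forward along birational morphisms. We may therefore assume that $(c,s)$ defines a morphism $X\to\PP^2$ whose generic fiber $X_L$ contains $Y$ as an open subset.

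The affine cone over $L$ given by
\[
u(\eta^{md}-cy^m)+\textstyle\sum_j\xi_j^{a_j}=\eta^m\xi_1\cdots\xi_r
\]
maps rationally to $Y$. It has the smooth rational point $\xi=(1,-1,0,\ldots,0)$, $y=\eta=0$. By the Lang--Nishimura lemma, $X_L$ has a rational point. This gives a section $\sigma$ of $X\to\PP^2$ defined outside a finite set.

Let $\beta\in H^i_{\et}(X,\Z/N)$ with $0<i\leq r$. By Lemma \ref{lem:monodromy}, its restriction to $Y$ comes from some $\beta_0\in H^i(L,\Z/N)$. The class $\beta-\beta_0$ on the smooth variety $X_L$ vanishes at the generic point. By Bloch--Ogus \cite{BO} it vanishes on every local ring of $X_L$, and hence at the rational point. So $\beta_0$ is the value of $\sigma^*\beta$ at the generic point of $\PP^2$. It is therefore unramified on $\PP^2$, and so it is zero.

The last assertion follows because $H^i_{\et}(X,\Z/N)\to H^i_{ur}(X,\Z/N)$ is surjective for $i\leq2$; see \cite[\S4.2]{CT}.
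\end{proof}

\section{A non-vanishing result}\label{sec:nonvan}
We return to arbitrary weights and to any $k$ satisfying \eqref{eq:k}. Consider the symbol
\[
\alpha=(c,t_1,\ldots,t_r)\in H^n(K,\Z/m).
\]

\subsubsection*{The class $\alpha$}

\begin{prop}\label{prop:unram}
The class $\alpha$ lies in $H^n_{ur}(K/\C,\Z/m)$.
\end{prop}

\begin{proof}
Let $\nu$ be a discrete valuation of $K/\C$ with completion $K_\nu$. The residue $\partial_\nu$ factors through the cohomology of $K_\nu$. So $\partial_\nu\alpha=0$ if one of $c,t_1,\ldots,t_r$ is an $m$-th power in $K_\nu$. Suppose that none of them is. We will show that all of them are units at $\nu$, which again gives $\partial_\nu\alpha=0$.

First, $\nu(P(y))\leq0$. Indeed, let $\theta^m=c$. The extension $K_\nu(\theta)/K_\nu$ is cyclic, and its degree $e>1$ divides $m$. By \eqref{eq:k} we have $e>k$, so $\theta,\ldots,\theta^k$ have trace zero. Thus $1-\sum_j\theta^jy_j$ has trace $e$, which is a unit, and so it cannot have positive valuation. This applies to each of the $m$ factors of $P(y)$.

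By Hensel's lemma, an element congruent to $\pm1$ modulo the maximal ideal is an $m$-th power. So if $x\in K_\nu^*$ is not an $m$-th power, then
\[
\nu(1\pm x)=\min(0,\nu(x)).
\]
For $x=t_j$, this shows that $\nu(h_j)$ equals $w_j\nu(t_j)$ if $\nu(t_j)\geq0$, and $W_{j-1}|\nu(t_j)|$ otherwise. In both cases $\nu(h_j)\geq|\nu(t_j)|$. For $x=c$ it gives $\nu\bigl(c/(1+c)^2\bigr)=|\nu(c)|$. For $x=cs^m$ it gives
\[
\nu(1-cs^m)=\min(0,\nu(cs^m))\leq\frac{\nu(cs^m)}m=\nu(s)+\frac{\nu(c)}m.
\]
The last two statements imply $\nu(u^{-1})\geq|\nu(c)|-\nu(c)/m\geq|\nu(c)|/2$. From \eqref{eq:main} we now get
\[
0\geq\nu(P(y))=\nu(u^{-1})+\nu(f)\geq\frac{|\nu(c)|}2+\sum_{j=1}^r|\nu(t_j)|.
\]
Therefore $\nu(c)=\nu(t_1)=\cdots=\nu(t_r)=0$.
\end{proof}

\begin{prop}\label{prop:order}
The class $\alpha$ has order $m$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the algebraic closure of $\Q(\lambda)$ in $\C$. The hypersurface $V$ is defined over $F_\Lambda=\Lambda(c,t_1,\ldots,t_r)$. By Lemma \ref{lem:standard}(iii), it is enough to show that $\alpha$ has order $m$ over $F_\Lambda(V)$.

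Put $F_0=\overline\Q(c,t_1,\ldots,t_r)$ and $\Omega=\bigcup_{e\geq1}F_0((\varepsilon^{1/e}))$. Since $\lambda$ is transcendental, we can embed $\Lambda$ in the field of Puiseux series over $\overline\Q$ so that $\lambda\mapsto\varepsilon^{-1}$. This gives an embedding $F_\Lambda\subset\Omega$ over $F_0$. By Lemma \ref{lem:standard}(i) and (ii), the symbol $(c,t_1,\ldots,t_r)$ has order $m$ over each $F_0((\varepsilon^{1/e}))$, and hence over $\Omega$.

On the line $y=0$, the equation \eqref{eq:V} becomes
\[
\varepsilon(1+c)^2(1-cs^m)-cfs=0.
\]
Modulo $\varepsilon$ it has the simple root $s=0$, which lifts to a simple root in $F_0[[\varepsilon]]$. So the integral variety $V_\Omega$ has a smooth rational point. By Lemma \ref{lem:standard}(ii), the symbol has order $m$ over $\Omega(V)$. It therefore has order $m$ over the subfield $F_\Lambda(V)$.
\end{proof}

\subsubsection*{The examples}

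\begin{thm}\label{thm:main}
Let $m,n\geq2$ and $k\geq1$. Suppose that $k$ is smaller than every prime factor of $m$ and that $m\leq kd_{n-1}$. For the Sylvester weights $w$, the variety $X=X(m,k,w)$ is rationally connected of dimension $n+k$, and $\alpha\in H^n_{ur}(X,\Z/m)$ has order $m$. If $k=1$ and $n\geq3$, then $X$ has properties \textup{(i)} and \textup{(ii)} of Theorem \ref{intro:main}.
\end{thm}

\begin{proof}
The first assertion combines Corollary \ref{cor:rc} with Propositions \ref{prop:unram} and \ref{prop:order}. Property (i) is Theorem \ref{thm:van}, and property (ii) is Proposition \ref{prop:cubic}.
\end{proof}

Theorem \ref{intro:main} is the case $k=1$. Theorem \ref{intro:primes} is the case $m=\ell$ and $k=\lceil\ell/d_{n-1}\rceil$; here $k<\ell$ because $d_{n-1}\geq2$. The next statement contains Theorem \ref{intro:uni}.

\begin{thm}\label{thm:uni}
Let $m,n\geq2$, with $m$ prime or $m\leq n$. Put $k=\max(1,m-n+1)$ and $w=(k,1,\ldots,1)$. Then $X=X(m,k,w)$ has dimension $\max(m,n)+1$, and $\alpha\in H^n_{ur}(X,\Z/m)$ has order $m$. Moreover, $X$ is unirational, and the least degree of a unirational parametrization of $X$ is $m$.
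\end{thm}

\begin{proof}
Condition \eqref{eq:k} holds, since either $k=1$ or $m$ is a prime larger than $k$. So Propositions \ref{prop:unram} and \ref{prop:order} apply. Proposition \ref{prop:uni} gives a parametrization of degree at most $m$. The unramified class $\alpha$ vanishes in any finite extension of $K$ that is purely transcendental over $\C$. By the transfer argument, the degree of such an extension is divisible by $m$.
\end{proof}

\begin{rem}
For a rationally connected smooth projective variety, $H^3_{ur}(X,\Z/m)$ is the $m$-torsion in the group of integral Hodge classes of degree $4$ modulo algebraic classes \cite{CTV}. Theorem \ref{intro:main} thus gives, for each $2\leq m\leq6$, a rationally connected fourfold with trivial Brauer group on which this quotient has an element of order $m$.
\end{rem}

\subsubsection*{Remaining questions}
Taking products with projective spaces, we see that Theorem \ref{intro:main} realizes every triple $(N,n,m)$ of dimension, degree and order with $2\leq n\leq N-1$ and $2\leq m\leq d_{n-1}$. Whether the degree $n=N$ can occur is asked, for $m=2$, in \cite{Sch21}, and we do not address it. Nor do we prove any upper bound for the order.

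\begin{question}
Is the order of an unramified class on a rationally connected variety of dimension $N$ at most doubly exponential in $N$? For fixed $n$, can the dimension in Theorem \ref{intro:primes} be replaced by one that is $o(\ell)$?
\end{question}

A positive answer to the next question would give the whole of Asok's theorem in dimension $n+1$. For $m=2$ and $m=3$, only the vanishing remains to be proved.

\begin{question}
For $X$ as in Theorem \ref{thm:main} with $k=1$, is $H^i_{ur}(X,\Z/m)=0$ for $3\leq i<n$? Is $X$ unirational?
\end{question}

\end{document}
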